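\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{\bf\Large Ramsey numbers of odd cycles beyond the pseudorandom bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For fixed odd $\ell$, both random graphs and optimally pseudorandom $C_\ell$-free graphs give $R(C_\ell,t)\ge t^{1+1/(\ell-2)-o(1)}$. We prove that
$R(C_\ell,t)\ge t^{1+9/(8\ell-6)-o(1)}$.
Thus the term $(1+o(1))/\ell$ in the exponent, which goes back to Spencer in 1977, can be improved by a constant factor. The construction uses very unbalanced bipartite graphs of large girth, obtained from a unitary group in a division algebra. The same graphs yield hypergraphs of large girth, in every uniformity, that are polynomially denser than the probabilistic ones. Finally, we show that $r$-uniform hypergraphs of girth five can have $n^{3/2-o(1)}$ edges for every $r$.
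\end{abstract}

\section{Introduction}
Given a graph $F$, the \textit{Ramsey number} $R(F,t)$ is the least $n$ such that every $F$-free graph on $n$ vertices has an independent set of size $t$. An \textit{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues are at most $\lambda$ in absolute value. It is \textit{optimally pseudorandom} if $\lambda=O(\sqrt d)$.

Mubayi and Verstra\"ete~\cite{MV} showed that an $F$-free $(n,d,\lambda)$-graph gives, up to logarithmic factors, the bound
\begin{align}\label{equ:MV}
R(F,t)\gtrsim t\cdot \frac{d}{\lambda}\qquad\text{for } t\approx \frac{n}{d}.
\end{align}
This led Liu, Mubayi and Munh\'a Correia~\cite{LMM} to study the largest exponent $\exp(F)$ such that $F$-free optimally pseudorandom graphs can have degree about $n^{\exp(F)}$. When $F$ is a clique, the exponent of $R(F,t)$ is now known by the work of Mattheus and Verstra\"ete~\cite{MaV} and Brada\v{c}~\cite{Bradac}.

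For odd cycles the situation is different. The pseudorandom Tur\'an problem is solved, as $\exp(C_\ell)=2/\ell$ (see~\cite{AK,KS}), but the Ramsey problem is wide open. Let
\begin{align*}
\kappa(\ell)=\liminf_{t\to\infty}\frac{\log (R(C_\ell,t)/t)}{\log t}.
\end{align*}
Erd\H{o}s~\cite{Erdos} proved that $\kappa(\ell)>0$. The bounds of Spencer~\cite{Spencer} and of Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} give, for odd $\ell$,
\begin{align*}
\frac{1}{\ell-2}\le \kappa(\ell)\le\frac{2}{\ell-1}.
\end{align*}
The $C_\ell$-free process~\cite{BK} and~\eqref{equ:MV} improve only the logarithmic factors in Spencer's bound. In fact~\eqref{equ:MV} cannot do more: a $C_\ell$-free $(n,d,\lambda)$-graph satisfies $(d/\lambda)^{\ell-2}=O(n/d)$ by~\cite[Proposition~4.12]{KS}.

Using generalized polygons, Conlon, Mattheus, Mubayi and Verstra\"ete~\cite{CMMV} proved that $\kappa(5)\ge 3/7$ and $\kappa(7)\ge 1/4$. For longer odd cycles, Campos, Jenssen, Michelen, Pfender and Sahasrabudhe~\cite{CJMPS} obtained $\kappa(\ell)\ge 2/(2\ell-5)$. So all general lower bounds have had the form $1/\ell+O(1/\ell^2)$. Our main result improves the leading term.

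\begin{theorem}\label{THM:Ramsey}
For every fixed odd integer $\ell\ge3$ we have
\begin{align*}
R(C_\ell,t)=\Omega\left(t\left(\frac{t}{\log^2t}\right)^{\frac{9}{8\ell-6}}\right).
\end{align*}
In particular, $\kappa(\ell)\ge \frac{9}{8\ell-6}$. Moreover, the graphs giving this bound have no odd cycle of length at most $\ell$.
\end{theorem}

\textbf{Remark.} Theorem~\ref{THM:Ramsey} improves the exponent of~\cite{CJMPS} for all odd $\ell\ge17$. It does not determine $\kappa(\ell)$: for large odd $\ell$, the product $\ell\kappa(\ell)$ is now known to lie between $9/8$ and $2+o(1)$. The method does not apply to even cycles.
\medskip

It was shown in~\cite{CMMV} that lower bounds for $R(C_\ell,t)$ follow from dense unbalanced bipartite graphs of girth greater than $2\ell$. Thick generalized polygons supply such graphs only for bounded $\ell$. We obtain a substitute for every $\ell$.

\begin{theorem}\label{THM:bigraph}
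There are absolute constants $C$ and $p_0$ such that the following holds for every integer $\ell\ge3$ and every prime $p\ge p_0$ with $p\equiv3\pmod 7$. There is a bipartite graph with parts $A$ and $B$ such that
\begin{itemize}
\item vertices in $A$ have degree $p+1$ and vertices in $B$ have degree $p^3+1$,
\item there is no cycle of length at most $2\ell$, and
\item $Cp^{8\ell/3}\le |B|\le 2Cp^{8\ell/3}$.
\end{itemize}
\end{theorem}

If $b$ is the larger degree, then the graph in Theorem~\ref{THM:bigraph} has $b^{8\ell/9+O(1)}$ vertices. A random construction needs $b^{\ell-O(1)}$ vertices, even when the smaller degree is a constant. This is the source of the factor $9/8$.

Our next results concern the hypergraph Tur\'an problem behind these constructions. A \textit{Berge cycle} of length $k\ge2$ consists of distinct edges $e_1,\ldots,e_k$ and distinct vertices $v_1,\ldots,v_k$ with $v_j\in e_j\cap e_{j+1}$, where indices are taken modulo $k$. Let $\ex_r(n,\mathcal{B}_{\le\ell})$ be the maximum number of edges in an $r$-uniform hypergraph on $n$ vertices with no Berge cycle of length at most $\ell$. The deletion method gives the lower bound $\Omega(n^{1+1/(\ell-1)})$. For general $r$ and $\ell$, the only improvements that we know of are logarithmic (see~\cite{ST}). The following bound has a larger exponent for all $\ell\ge7$.

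\begin{theorem}\label{THM:hypergraph}
For all fixed $r\ge3$ and $\ell\ge3$ we have $\ex_r(n,\mathcal{B}_{\le\ell})=\Omega\big(n^{1+\frac{9}{8\ell-3}}\big)$.
\end{theorem}

The case $\ell=4$ is the hypergraph version of the $\{K_3,C_4\}$ problem discussed in~\cite{LMM}. Choosing one pair from each edge gives a $C_4$-free graph, so $\ex_r(n,\mathcal{B}_{\le4})=O(n^{3/2})$. Lazebnik and Verstra\"ete~\cite{LV} proved that this is sharp for $r=3$. The lower bound $n^{3/2-o(1)}$ for all $r$ was asserted in~\cite{TV}. Haymaker, Tait and Timmons~\cite{HTT} found an obstacle to the intended argument and overcame it for $r\in\{4,5,6\}$. We settle all uniformities.

\begin{theorem}\label{THM:five}
For every fixed $r\ge3$ we have $\ex_r(n,\mathcal{B}_{\le4})\ge n^{3/2}e^{-O(\sqrt{\log n})}$.
\end{theorem}

We prove Theorem~\ref{THM:bigraph} in Section~\ref{SEC:bigraph}, Theorem~\ref{THM:Ramsey} in Section~\ref{SEC:Ramsey}, and Theorems~\ref{THM:hypergraph} and~\ref{THM:five} in Section~\ref{SEC:hyper}. Logarithms are natural. We will use freely that every reduced residue class to a fixed modulus contains a prime in $(x,2x]$ once $x$ is large.

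\section{Unbalanced bipartite graphs of large girth}\label{SEC:bigraph}
In this section we prove Theorem~\ref{THM:bigraph}. Our graph is the quotient of a biregular tree by a congruence subgroup of a unitary group.

Bounding girth through congruences goes back to Margulis~\cite{Margulis} and to Lubotzky, Phillips and Sarnak~\cite{LPS}. Quotients of the tree used here were studied as Ramanujan bigraphs in~\cite{BC,EFMP}. Lubotzky and Meshulam~\cite{LM} used reduced norms in a division algebra to bound the injectivity radius of Ramanujan complexes, and Lemma~\ref{LEM:displacement} is an argument of that kind. The point for us is numerical: level $N$ costs a factor $N^8$ in the number of vertices, and it forces a nonzero integer to be divisible by $N^3$. No spectral information is needed.

\subsection{The group and the tree}
We use the division algebra associated with Mumford's fake projective plane (see~\cite{Kato}). Let $\zeta=e^{2\pi i/7}$ and $L=\Q(\zeta)$. The automorphism $\sigma\colon\zeta\mapsto\zeta^2$ has order three, and its fixed field is $E=\Q(\sqrt{-7})$. Write $\Z_E$ for the ring of integers of $E$. Let
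\begin{align*}
\omega=\frac{-1+\sqrt{-7}}{2},\qquad \mu=\frac{\omega}{\bar\omega},\qquad
\Pi=\begin{pmatrix}0&1&0\\0&0&1\\ \mu&0&0\end{pmatrix}.
\end{align*}
Identify $x\in L$ with the matrix $\mathrm{diag}(x,\sigma x,\sigma^2x)$, and define
\begin{align*}
D=L\oplus L\Pi\oplus L\Pi^2\subset M_3(\mathbb{C}).
\end{align*}
Since $\Pi x=\sigma(x)\Pi$ and $\Pi^3=\mu$, this is a cyclic algebra of degree three over $E$. Its reduced trace and reduced norm are the matrix trace and determinant. We use $*$ for the conjugate transpose.

\begin{lemma}\label{LEM:division}
The algebra $D$ is closed under $*$, and $\det x\ne0$ for every nonzero $x\in D$.
\end{lemma}
\begin{proof}
Since $|\mu|=1$, we have $\Pi^*=\Pi^{-1}=\mu^{-1}\Pi^2$. Also $x^*=\bar x$ for $x\in L$. This proves the first statement.

A cyclic algebra of prime degree is a division algebra unless its parameter is a norm. We have $2=\omega\bar\omega$, where $(\omega)$ and $(\bar\omega)$ are distinct primes of $E$. As $2$ has order three modulo $7$, the prime $(\omega)$ is inert in $L$. Hence every norm from $L^\times$ has $(\omega)$-adic valuation divisible by three. The valuation of $\mu$ is one, so $D$ is a division algebra.
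\end{proof}

Let $\mathbf{G}$ be the algebraic group over $\Q$ with
\begin{align*}
\mathbf{G}(\Q)=\{\gamma\in D\colon \gamma\gamma^*=1,\ \det\gamma=1\}.
\end{align*}
Fix a maximal $\Z_E$-order $\cO_0$ in $D$ and let $\cO=\cO_0\cap\cO_0^*$. Then $\cO$ is an order with $\cO^*=\cO$, and the trace and determinant map $\cO$ into $\Z_E$.

A prime $p\equiv3\pmod7$ is inert in $E$. Thus $E_p=E\otimes\Q_p$ is the unramified quadratic extension of $\Q_p$, with ring of integers $R_p=\Z_E\otimes\Z_p$. For an $R_p$-lattice $\Lambda$ in a Hermitian space over $E_p$, let $\Lambda^\vee$ denote its dual lattice.

\begin{lemma}\label{LEM:local}
There is a constant $p_1$ such that for every prime $p\ge p_1$ with $p\equiv3\pmod7$ the following holds. There are a three-dimensional Hermitian space $V$ over $E_p$, a lattice $\Lambda_0=\Lambda_0^\vee$ in $V$, and an isomorphism $D\otimes\Q_p\cong\mathrm{End}(V)$ that takes $*$ to the adjoint and $\cO\otimes\Z_p$ to $\mathrm{End}(\Lambda_0)$.
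\end{lemma}
\begin{proof}
At all but finitely many primes, $D$ splits and $\cO$ is maximal. At such a prime $p$ we may write $D\otimes\Q_p=\mathrm{End}(V)$ and $\cO\otimes\Z_p=\mathrm{End}(\Lambda_0)$. The involution $*$ acts nontrivially on the centre $E_p$, so it is the adjoint for some nondegenerate Hermitian form on $V$. Now $\mathrm{End}(\Lambda_0^\vee)=\mathrm{End}(\Lambda_0)^*=\mathrm{End}(\Lambda_0)$. Hence $\Lambda_0^\vee$ is a power of $p$ times $\Lambda_0$, and rescaling the form makes $\Lambda_0$ self-dual.
\end{proof}

Fix a prime $p$ as in Lemma~\ref{LEM:local}, so that $\mathbf{G}(\Q_p)=\mathrm{SU}(V)$. Let $\mathcal{V}_B$ be the set of self-dual lattices in $V$, and let $\mathcal{V}_A$ be the set of lattices $M$ with $pM^\vee\subset M\subsetneq M^\vee$. Define a bipartite graph $\mathcal{T}$ by joining $M\in\mathcal{V}_A$ to $\Lambda\in\mathcal{V}_B$ when $M\subset\Lambda$. This is the Bruhat--Tits building of $\mathrm{SU}(V)$. We need two standard facts.

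\begin{fact}[see e.g.~\cite{Tits,BC}]\label{FACT:tree}
The graph $\mathcal{T}$ is a tree. Vertices in $\mathcal{V}_A$ have degree $p+1$, and vertices in $\mathcal{V}_B$ have degree $p^3+1$. The group $\mathrm{SU}(V)$ acts on $\mathcal{T}$, preserves both parts, and is transitive on $\mathcal{V}_B$.
\end{fact}

\begin{fact}[Borel~\cite{Borel}]\label{FACT:Borel}
Let $\mathbb{A}_f$ be the ring of finite adeles of $\Q$. For every linear algebraic group $\mathbf{G}$ over $\Q$ and every compact open subgroup $K$ of $\mathbf{G}(\mathbb{A}_f)$, the set $\mathbf{G}(\Q)\backslash\mathbf{G}(\mathbb{A}_f)/K$ is finite.
\end{fact}

If $\Lambda,\Lambda'\in\mathcal{V}_B$ have a common neighbor $M$, then $\Lambda'\subset M^\vee\subset p^{-1}M\subset p^{-1}\Lambda$. By induction, for all $\Lambda,\Lambda'\in\mathcal{V}_B$,
\begin{align}\label{equ:distance}
\dist(\Lambda,\Lambda')=2k\quad\Longrightarrow\quad \Lambda'\subset p^{-k}\Lambda.
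\end{align}

\subsection{Proof of Theorem~\ref{THM:bigraph}}
Let $N>p$ be a prime with $N\equiv3\pmod7$, and define
\begin{align*}
\Gamma=\mathbf{G}(\Q)\cap\cO[1/p],\qquad
\Gamma(N)=\{\gamma\in\Gamma\colon \gamma-1\in N\cO[1/p]\}.
\end{align*}
Both groups act on $\mathcal{T}$. We first bound the size of the quotient.

\begin{lemma}\label{LEM:orbits}
There is an absolute constant $h$ such that $\Gamma(N)$ has at most $hN^8$ orbits on $\mathcal{V}_B$.
\end{lemma}
\begin{proof}
For every prime $q$ let $K_q=\mathbf{G}(\Q_q)\cap(\cO\otimes\Z_q)$, and let $K=\prod_qK_q$. Let $h$ be the number of double cosets given by Fact~\ref{FACT:Borel}. It does not depend on $p$ or $N$.

The stabilizer of $\Lambda_0$ in $\mathbf{G}(\Q_p)$ is $K_p$, so $\mathcal{V}_B=\mathbf{G}(\Q_p)/K_p$ by Fact~\ref{FACT:tree}. Regard $g,g'\in\mathbf{G}(\Q_p)$ as adeles that equal $1$ at all other primes, and suppose that $g'\in\gamma gK$ with $\gamma\in\mathbf{G}(\Q)$. The components at $q\ne p$ show that $\gamma\in K_q$, and so $\gamma\in\Gamma$. The component at $p$ shows that $g'K_p=\gamma gK_p$. Therefore $\Gamma$ has at most $h$ orbits on $\mathcal{V}_B$.

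The group $\Gamma(N)$ is the kernel of reduction modulo $N$. By Lemma~\ref{LEM:local} applied to $N$, the image of this reduction lies in the special unitary group of a three-dimensional Hermitian space over $\mathbb{F}_{N^2}$. Hence
\begin{align*}
[\Gamma:\Gamma(N)]\le N^3(N^2-1)(N^3+1)\le N^8,
\end{align*}
and the lemma follows.
\end{proof}

The next lemma is where the division algebra is used.

\begin{lemma}\label{LEM:displacement}
Suppose that $\gamma\in\Gamma(N)\setminus\{1\}$, $\Lambda\in\mathcal{V}_B$ and $\dist(\Lambda,\gamma\Lambda)=2k$. Then $N^3\le6p^k$.
\end{lemma}
\begin{proof}
Let $\delta=\det(\gamma-1)$. By Lemma~\ref{LEM:division} we have $\delta\ne0$. Since $\gamma$ is a unitary complex matrix of determinant one, its characteristic polynomial is $X^3-(\tr\gamma)X^2+(\overline{\tr\gamma})X-1$. Consequently,
\begin{align*}
\delta=\tr\gamma-\overline{\tr\gamma}\qquad\text{and}\qquad|\delta|\le6.
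\end{align*}
As $\gamma-1\in N\cO[1/p]$, we have $\delta\in N^3\Z_E[1/p]$. By~\eqref{equ:distance}, the matrix of $\gamma$ in a basis of $\Lambda$ has entries in $p^{-k}R_p$. So $\tr\gamma$, its conjugate, and $\delta$ all lie in $p^{-k}R_p$.

It follows that $p^k\delta/N^3$ is integral at every prime. A nonzero element of $\Z_E$ has absolute value at least one, so $N^3\le p^k|\delta|\le6p^k$.
\end{proof}

Now we are ready to prove Theorem~\ref{THM:bigraph}.

\begin{proof}[Proof of Theorem~\ref{THM:bigraph}]
Take $p_0\ge p_1$ sufficiently large, and choose a prime $N\equiv3\pmod7$ with
\begin{align*}
(6p^\ell)^{1/3}<N\le2(6p^\ell)^{1/3}.
\end{align*}
Note that $N>p$ because $\ell\ge3$. By Lemma~\ref{LEM:displacement}, every nonidentity element of $\Gamma(N)$ moves every vertex of $\mathcal{V}_B$ a distance at least $2\ell+2$. It therefore moves every vertex of $\mathcal{V}_A$ a distance at least $2\ell>2$. Hence $H=\Gamma(N)\backslash\mathcal{T}$ is a simple bipartite graph and $\mathcal{T}\to H$ is a covering map. In particular, $H$ has the required degrees.

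A cycle in $H$ lifts to a non-backtracking walk of the same length from some $\Lambda\in\mathcal{V}_B$ to $\gamma\Lambda$, where $\gamma\in\Gamma(N)$. Since $\mathcal{T}$ is a tree, this walk is a shortest path and $\gamma\ne1$. So the cycle has length at least $2\ell+2$.

By Lemma~\ref{LEM:orbits}, the part $\Gamma(N)\backslash\mathcal{V}_B$ has at most $Cp^{8\ell/3}$ vertices, where $C=2^86^{8/3}h$. A disjoint union of a suitable number of copies of $H$ satisfies $Cp^{8\ell/3}\le|B|\le2Cp^{8\ell/3}$.
\end{proof}

\section{Lower bound for odd cycles}\label{SEC:Ramsey}
In this section we deduce Theorem~\ref{THM:Ramsey} from Theorem~\ref{THM:bigraph}. We place a random complete bipartite graph on each neighborhood, count independent sets, and pass to a random subset. This is the method of~\cite{CMMV}, which builds on~\cite{MaV,MV}. We include the argument, since it is short for our parameters.

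We will use the following form of the Kleitman--Winston lemma.

\begin{lemma}[see e.g.~\cite{KLRS}]\label{LEM:KW}
Let $G$ be a graph on $n$ vertices, let $\beta\in[0,1]$, and let $f$ and $s$ be positive integers with $s\ge e^{-\beta f}n$. Suppose that every set $X$ of at least $s$ vertices spans at least $\beta\binom{|X|}{2}$ edges. Then for every $t\ge f$, the number of independent sets of size $t$ in $G$ is at most $\binom nf\binom{s}{t-f}$.
\end{lemma}

Fix an odd integer $\ell\ge3$; implicit constants may depend on $\ell$. Let $p\equiv3\pmod7$ be a large prime and let $H$ be the graph given by Theorem~\ref{THM:bigraph}. Write
\begin{align*}
a=p+1,\qquad b=p^3+1,\qquad m=|B|,\qquad n=|A|=\frac{mb}{a}.
\end{align*}
Note that $\log n=\Theta(\log p)=o(a)$.

Give each edge $xy$ of $H$ an independent uniformly random label $c(xy)\in\mathbb{F}_2$. Let $G$ be the graph on $A$ in which $x$ and $x'$ are adjacent if they have a common neighbor $y\in B$ with $c(xy)\ne c(x'y)$. Since $H$ is $C_4$-free, such a vertex $y$ is unique.

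\begin{lemma}\label{LEM:odd}
The graph $G$ has no odd cycle of length at most $\ell$.
\end{lemma}
\begin{proof}
Take a cycle of length $k\le\ell$ in $G$, and replace each of its edges $xx'$ by the path $xyx'$ in $H$. These paths form a connected subgraph $T$ of $H$ with at most $2\ell$ edges, so $T$ is a tree. Fix a root of $T$, and let $\phi(x)\in\mathbb{F}_2$ be the sum of the labels on the path in $T$ from the root to $x$. For every edge $xx'$ of the cycle,
\begin{align*}
\phi(x)+\phi(x')=c(xy)+c(x'y)=1.
\end{align*}
Thus $\phi$ properly colors the cycle with two colors, and $k$ is even.
\end{proof}

Let $s=\lceil4m/a\rceil$ and $\beta=m/s^2$. For large $p$ we have $s\le5m/a$ and $\beta<1$.

\begin{lemma}\label{LEM:dense}
With positive probability, every $X\subset A$ with $|X|\ge s$ spans at least $\beta\binom{|X|}{2}$ edges of $G$.
\end{lemma}
\begin{proof}
First fix a set $X$ of size exactly $s$. For each $y\in B$, choose $\lfloor|N_H(y)\cap X|/2\rfloor$ disjoint pairs in $N_H(y)\cap X$. The total number $P$ of chosen pairs satisfies
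\begin{align*}
P\ge\frac12\sum_{y\in B}\big(|N_H(y)\cap X|-1\big)=\frac{as-m}{2}\ge\frac{3m}{2}.
\end{align*}
The pairs are distinct because $H$ is $C_4$-free. Whether they are edges of $G$ depends on disjoint sets of labels, so they are edges independently, each with probability $1/2$. By Hoeffding's inequality, the probability that fewer than $P/3$ of them are edges is at most $e^{-P/18}\le e^{-m/12}$.

There are at most $n^s\le e^{5m(\log n)/a}=e^{o(m)}$ choices for $X$. So with positive probability every set of size $s$ spans at least $m/2\ge\beta\binom s2$ edges. The statement for larger sets follows by averaging over their subsets of size $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:Ramsey}]
Fix labels for which the conclusion of Lemma~\ref{LEM:dense} holds. Let
\begin{align*}
f=\lceil\beta^{-1}\log n\rceil\qquad\text{and}\qquad t_p=\lceil f\log n\rceil.
\end{align*}
Since $\beta^{-1}=\Theta(m/a^2)$, we have
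\begin{align}\label{equ:tp}
t_p=\Theta\big(p^{8\ell/3-2}\log^2p\big).
\end{align}
In particular $f\le t_p\le s/2$ for large $p$. Also $e^{-\beta f}n\le1\le s$ and $n^f\le e^{t_p}$. By Lemma~\ref{LEM:KW}, the number of independent sets of size $t_p$ in $G$ is at most
\begin{align*}
\binom nf\binom{s}{t_p-f}\le e^{t_p}\binom{s}{t_p}\le\left(\frac{e^2s}{t_p}\right)^{t_p}.
\end{align*}

Keep each vertex independently with probability $\rho=t_p/(10s)$. The expected number of surviving independent sets of size $t_p$ is at most $(e^2/10)^{t_p}<1$. The expected number of surviving vertices is $\rho n\ge t_pb/50$. Delete one vertex from each surviving independent set of size $t_p$. For some outcome, this leaves an induced subgraph of $G$ with at least $t_pb/50-1$ vertices and no independent set of size $t_p$. By Lemma~\ref{LEM:odd}, it has no odd cycle of length at most $\ell$.

Finally, let $t$ be large. By~\eqref{equ:tp} we can choose a prime $p\equiv3\pmod7$ with $t_p\le t=O(t_p)$. Then $p^{8\ell/3-2}=\Theta(t/\log^2t)$, and hence
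\begin{align*}
R(C_\ell,t)\ge R(C_\ell,t_p)=\Omega(tp^3)=\Omega\left(t\left(\frac{t}{\log^2t}\right)^{\frac9{8\ell-6}}\right).
\end{align*}
This completes the proof of Theorem~\ref{THM:Ramsey}.
\end{proof}

\section{Hypergraphs of large girth}\label{SEC:hyper}
\subsection{Proof of Theorem~\ref{THM:hypergraph}}
Given a large integer $n$, choose a prime $p\equiv3\pmod7$ such that the graph $H$ from Theorem~\ref{THM:bigraph} satisfies
\begin{align*}
\frac{2|B|}{p+1}\le n=O\big(p^{8\ell/3-1}\big).
\end{align*}
Form $S\subset B$ by keeping each vertex independently with probability $1/(p+1)$. Let $\mathcal{H}$ be the $r$-uniform hypergraph on $S$ whose edges are those sets $N_H(x)\cap S$, $x\in A$, that have size exactly $r$. Different vertices $x$ give different edges, since $H$ is $C_4$-free. A Berge cycle of length $k$ in $\mathcal{H}$ gives a cycle of length $2k$ in $H$, so $\mathcal{H}$ has no Berge cycle of length at most $\ell$.

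As $p\to\infty$, each $x\in A$ gives an edge with probability $1/(e\cdot r!)+o(1)$. By the Chernoff bound, $|S|\le n$ with probability $1-o(1)$. So for some outcome, $\mathcal{H}$ has at most $n$ vertices and
\begin{align*}
\Omega(|A|)=\Omega\big(p^{8\ell/3+2}\big)=\Omega\big(n^{1+\frac9{8\ell-3}}\big)
\end{align*}
edges. \qed

\subsection{Proof of Theorem~\ref{THM:five}}
Following Ruzsa~\cite{Ruzsa} (see also~\cite{HTT}), we combine a parabola over a finite field with Behrend's sphere~\cite{Behrend}. The sphere excludes a cycle when the corresponding linear equation expresses one variable as a convex combination of the others. With integer coefficients, this fails for some cycles of length four. We take the coefficients from a number field, so that each cycle can be examined in a real embedding suited to it.

Fix a prime $q_0$ with $m:=(q_0-1)/2\ge r!$. Let $F$ be the maximal real subfield of $\Q(e^{2\pi i/q_0})$, with ring of integers $\Z_F$. Then $F$ has degree $m$, and its $m$ real embeddings give a dense image in $\mathbb{R}^m$. Every prime that is a primitive root modulo $q_0$ is inert in $F$.

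Assign a different embedding to each permutation of $(2,4,\ldots,2^r)$. Approximating these $r$-tuples and clearing denominators, we obtain $\lambda_1,\ldots,\lambda_r\in\Z_F$ such that
\begin{enumerate}
\item[(a)] every ordering of $\lambda_1,\ldots,\lambda_r$ occurs under some real embedding, and
\item[(b)] $\lambda_j+\lambda_k\ne2\lambda_i$ whenever $j\ne i$ and $k\ne i$.
\end{enumerate}

Let $d$ and $L$ be large integers. Using a fixed integral basis of $\Z_F$, identify $M=\Z_F^d$ with $\Z^{md}$, and let $M(L)$ be the set of vectors with all coordinates in $[-L,L]$. Let $\langle\cdot,\cdot\rangle$ be the standard $\Z_F$-valued bilinear form on $M$. There is a constant $C_1=C_1(r)$ such that $x+\lambda_iy\in M(C_1L)$ for all $x,y\in M(L)$, and such that $\langle y,y\rangle$ takes at most $(C_1dL^2)^m$ values on $M(L)$. So there is a set $Y\subset M(L)$ on which $\langle y,y\rangle$ is constant, with
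\begin{align*}
|Y|\ge\frac{L^{md}}{(C_1dL^2)^m}.
\end{align*}

Choose a prime $q\in(4L,8L]$ that is inert in $F$. Since $L$ is large, the $\lambda_i$ are distinct modulo $q$. The quotient $M/qM$ is a $d$-dimensional vector space over the field $\Z_F/q\Z_F$, and we identify it with the extension field $\mathbb{F}$ of degree $d$. The reduction map $y\mapsto\bar y\in\mathbb{F}$ is $\Z_F$-linear and is injective on $M(2L)$.

Let $\mathcal{H}$ be the $r$-partite hypergraph on $[r]\times M(C_1L)\times\mathbb{F}$ with edges
\begin{align*}
e(x,w,y)=\big\{(i,\ x+\lambda_iy,\ w+\lambda_i\bar y^2)\colon i\in[r]\big\}
\end{align*}
for $(x,w,y)\in M(L)\times\mathbb{F}\times Y$. Different triples give different edges. Thus $\mathcal{H}$ has at most $(C_2L)^{2md}$ vertices for some $C_2=C_2(r)$, and at least $L^{3md}/(C_1dL^2)^m$ edges. Taking $d=\lfloor\sqrt{\log n}\rfloor$ and $L=\lfloor n^{1/(2md)}/C_2\rfloor$ gives at most $n$ vertices and at least $n^{3/2}e^{-O(\sqrt{\log n})}$ edges.

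It remains to exclude short cycles. Suppose to the contrary that the edges $e(x_j,w_j,y_j)$, $j\in[k]$, form a Berge cycle with $2\le k\le4$, where the vertex $v_j$ lies in part $i_j$. We have $i_j\ne i_{j+1}$, since an edge has one vertex in each part. We also have $y_j\ne y_{j+1}$, since an edge is determined by $y$ and one of its vertices. Summing the equations for the common vertices gives
\begin{align}\label{equ:cycle}
\sum_{j=1}^k\lambda_{i_j}(y_{j+1}-y_j)=0\quad\text{in }M,\qquad
\sum_{j=1}^k\lambda_{i_j}(\bar y_{j+1}^2-\bar y_j^2)=0\quad\text{in }\mathbb{F}.
\end{align}

First suppose that $i_1,\ldots,i_k$ are distinct. The first equation in~\eqref{equ:cycle} can be written as
\begin{align*}
(\lambda_{i_k}-\lambda_{i_1})y_1=\sum_{j=2}^k(\lambda_{i_j}-\lambda_{i_{j-1}})y_j.
\end{align*}
By (a), there is a real embedding under which $\lambda_{i_1}<\cdots<\lambda_{i_k}$. Under this embedding the $y_j$ lie on one sphere in $\mathbb{R}^d$, and $y_1$ is a convex combination of the others with positive weights. Hence $y_1=y_2$, a contradiction.

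Otherwise $k=4$, and by symmetry we may assume that $i_1=i_3$. Let
\begin{align*}
\alpha=\lambda_{i_2}-\lambda_{i_1},\quad\alpha'=\lambda_{i_4}-\lambda_{i_1},\quad u=y_3-y_2,\quad u'=y_1-y_4.
\end{align*}
Subtracting $\lambda_{i_1}$ from every coefficient in~\eqref{equ:cycle}, we obtain
\begin{align*}
\alpha u+\alpha'u'=0\qquad\text{and}\qquad\alpha\bar u(\bar y_2+\bar y_3)+\alpha'\bar u'(\bar y_1+\bar y_4)=0.
\end{align*}
Since $\alpha\bar u\ne0$ in $\mathbb{F}$, it follows that $\bar y_2+\bar y_3=\bar y_1+\bar y_4$. By injectivity on $M(2L)$, we get $y_2+y_3=y_1+y_4$. As $\langle y,y\rangle$ is constant on $Y$, the parallelogram law now gives $\langle u,u\rangle=\langle u',u'\rangle$. This value is nonzero because $F$ is real and $u\ne0$. Therefore $\alpha^2=\alpha'^2$, and (b) implies that $\alpha=\alpha'$.

So $u'=-u$, that is, $y_1-y_4=y_2-y_3$. Together with $y_1+y_4=y_2+y_3$ this gives $y_1=y_2$, a contradiction. This completes the proof of Theorem~\ref{THM:five}. \qed

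\end{document}
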